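\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{prop}[lem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\VV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\Si}{\Sigma}
\newcommand{\hS}{\widehat\Sigma}
\newcommand{\hP}{\widehat\Phi}
\newcommand{\ot}{\otimes}
\newcommand{\we}{\wedge}
\newcommand{\ip}{\mathbin{\lrcorner}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Sym}{Sym}
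\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}

\title{Radial Poisson brackets on projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the Poisson brackets on projective space that have a radial submanifold in general position. Here a Poisson submanifold is called radial if some holomorphic $1$-form on it acts as the identity on the conormal bundle. Such a bracket always comes from an elliptic curve and belongs to one of four explicit series. The first series contains all nonzero Feigin--Odesskii brackets $q_{n,k}$. The other three give infinitely many further irreducible components of the varieties of Poisson brackets. One of these components contains a $10$-dimensional linear space of compatible brackets.
\end{abstract}

\maketitle

\section{Introduction}

The ground field is $\C$. We write $\P V$ for the space of lines in a vector space $V$ of dimension $n$.

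Poisson brackets on $\P^{n-1}$ have been classified only for $n\le 4$ (see \cite{CLN}, \cite{LPT}). In higher dimensions the central examples are the brackets $q_{n,k}(E)$ of Feigin and Odesskii \cite{FO}, attached to a stable bundle of degree $n$ and rank $k$ on an elliptic curve $E$. One would like to have a counterpart of the Belavin--Drinfeld classification of elliptic $r$-matrices \cite{BD}: an intrinsic property that forces a bracket to come from an elliptic curve, and a complete list of the brackets with this property. The purpose of this paper is to prove such a theorem.

The property is suggested by the work of Markarian and Polishchuk on compatible brackets. They showed in \cite[Sec.\ 2.1]{MP} that at each point of the normal elliptic curve $E\subset\P^{n-1}$, the conormal Lie algebra of $q_{n,1}(E)$ contains an element acting as the identity on the conormal space of $E$. We turn this into a definition, allowing submanifolds of any dimension.

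Let $\Pi$ be a Poisson bracket on $\P V$, and let $\Si\subsetneq\P V$ be a closed connected Poisson submanifold with ideal sheaf $\II$. We call $\Si$ {\it radial} if it carries a holomorphic $1$-form $\alpha$ with the following property: near each point of $\Si$ there is a holomorphic function $t$ on $\P V$ such that
\begin{equation}\label{radial}
dt|_\Si=\alpha,\qquad \{t,\OO\}\subset\II,\qquad \{t,h\}\equiv h \bmod \II^2\ \text{ for all } h\in\II.
\end{equation}
The form $\alpha$ is closed and has no zeros (Lemma \ref{polar}), so it defines a foliation of $\Si$. Let $\hS\subset V\setminus\{0\}$ be the cone over $\Si$. We say that $\Si$ is {\it in general position} if at least one of the following conditions holds:
\begin{itemize}
\item[(G1)] the addition map $\hS\times\hS\to V$ is generically two-to-one onto its image;
\item[(G2)] the leaves of $\alpha$ are compact, and in the product of two general leaves, the pairs of points at which their embedded tangent spaces meet form a subset of codimension $\ge2$.
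\end{itemize}
Condition (G1) says that a general point of the secant variety lies on a unique chord. Condition (G2) is automatic if $\Si$ is a curve or, more generally, if the leaves are linear spaces.

To state the answer, consider the following vector bundles $\FF$ on an elliptic curve $E$. Here $\EE,\EE_1,\EE_2$ are stable bundles of ranks $r,r_1,r_2$, and $M$ is a line bundle.
\[
\begin{array}{c|l|l|c}
\text{type}&\FF&\Phi&m\\ \hline
\mathrm I&\EE_1\ot\EE_2&\P^{r_1-1}\times\P^{r_2-1}&r_1+r_2\\
\mathrm{II}&S^2\EE\ot M,\ r\ge2&v_2(\P^{r-1})&r+1\\
\mathrm{III}&{\bigwedge}^2\EE\ot M,\ r\ge4&G(2,r)&2r-2\\
\mathrm{IV}&\Nm\EE,\ r\ge2&\P^{r-1}\times\P^{r-1}&2r
\end{array}
\]
In type IV the bundle $\EE$ lives on a connected \'etale double cover of $E$, and $\Nm\EE$ is the bundle on $E$ with fibers $\EE_{z'}\ot\EE_{z''}$, where $z',z''$ are the two preimages of a point. The decomposable tensors form a subvariety $\Si_\FF\subset\P(\FF^*)$ of dimension $m-1$, fibered over $E$ with fiber $\Phi$. We call it a {\it Jordan scroll}. When $\deg\FF>0$, formula \eqref{bracket} below defines a Poisson bracket $\Pi_\FF$ on $\P H^0(E,\FF)^*$.

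\medskip
\noindent
{\bf Theorem A}. {\it Let $\Pi$ be a Poisson bracket on $\P V$ with a radial submanifold $\Si$ in general position. Then there exist an elliptic curve $E$, a bundle $\FF$ of one of the types {\rm I--IV}, and an isomorphism $V^*\simeq H^0(E,\FF)$ that identifies $\Si$ with $\Si_\FF$ and $\Pi$ with a multiple of $\Pi_\FF$.}
\medskip

No restriction is placed on the rank of $\Pi$ or on the dimension of $\Si$. The next theorem shows that all four types occur, and locates the Feigin--Odesskii brackets among them. We write $\mu$ for the slope of a bundle. Recall that $q_{n,n-1}=0$.

\medskip
\noindent
{\bf Theorem B}. {\it (a) If $\mu(\FF)>2$, then $\Si_\FF$ is a radial submanifold of $\Pi_\FF$ in general position.

\noindent
(b) For all coprime $n,k$ with $0<k<n-1$, the bracket $q_{n,k}(E)$ has a radial submanifold in general position, which is a Jordan scroll of type {\rm I}.

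\noindent
(c) If $\FF$ is of type {\rm II}, {\rm III} or {\rm IV} and $\mu(\FF)>2$, then $\Pi_\FF$ is not isomorphic to a multiple of any $q_{n,k}(E')$.}
\medskip

Pym and Schedler \cite{PS} proved that for odd $n$ the brackets $q_{n,1}$ sweep out an irreducible component of the variety of Poisson brackets. Theorem A lets us prove a result of this kind for all four series.

\medskip
\noindent
{\bf Theorem C}. {\it Fix a type, and the ranks and degrees of the bundles defining $\FF$, so that $\mu(\FF)>4$. Set $n=\deg\FF$. As the curve and the bundles vary, the brackets projectively equivalent to nonzero multiples of $\Pi_\FF$ form an open subset of the variety of Poisson brackets on $\P^{n-1}$. Its closure is an irreducible component of dimension $n^2+1$.}
\medskip

Together with Theorem B(c), this gives three infinite series of elliptic components whose general member is not a bracket $q_{n,k}$. The first one is on $\P^{14}$.

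Odesskii--Wolf \cite{OW} and Hua--Polishchuk \cite{HP} constructed linear spaces of compatible brackets $q_{n,k}$, and for $k=1$ such spaces were classified in \cite{MP}. The idea of \cite{HP}, to let the curve move in an anticanonical system, also works outside type I.

\medskip
\noindent
{\bf Theorem D}. {\it Let $\EE$ be an exceptional bundle on a del Pezzo surface $S$ of degree $\ge3$, and let $\FF$ be $S^2\EE\ot M$ or ${\bigwedge}^2\EE\ot M$. Assume that $H^*(S,\FF\ot\omega_S)=0$ and $c_1(\FF)\cdot c_1(S)>0$. Then there is a linear map from $H^0(S,\omega_S^{-1})$ to the bivectors on $\P H^0(S,\FF)^*$ that sends an equation of a smooth anticanonical curve $C$ to a nonzero multiple of $\Pi_{\FF|_C}$. In particular, $\FF=S^2T_{\P^2}$ gives a $10$-dimensional space of compatible brackets on $\P^{26}$ whose general member is of type {\rm II}.}
\medskip

The existence of the brackets is the least novel part of these results. In type I, formula \eqref{bracket} is a form of Sklyanin's $r$-matrix bracket \cite{Sk}, and for a line bundle it is the functional realization of $q_{n,1}$ used in \cite{OW}. Feigin and Odesskii also defined brackets on moduli of $P$-bundles for any parabolic subgroup $P$ (see \cite{FO}). Types II and III should agree with their construction for symplectic and even orthogonal groups, although we neither prove nor use this. Type IV should correspond to the unitary group of the double cover, and we have not seen it in the literature.

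Theorem A stops short of a classification of all elliptic brackets. We do not know whether the general position assumption can be dropped, or whether radial submanifolds exist under some weaker natural hypothesis.

To prove Theorem A, we polarize the quadratic bivector lifting $\Pi$ and obtain a rational kernel on $\hS\times\hS$. Its poles produce the elliptic curve. Bott's vanishing theorem shows that the fibers of $\Si$ are homogeneous, and the residue of the kernel gives a nonzero prolongation of their automorphism algebra. The classifications of Cartan--Kobayashi--Nagano and Belavin--Drinfeld then leave the four types above.

\section{Some facts about Jordan scrolls and radial submanifolds}

\subsection{Hermitian representations}

For a subvariety $\Phi\subset\P W$ with cone $\hP\subset W\setminus\{0\}$, we denote by $\Aut(\hP)\subset\operatorname{GL}(W)$ the group preserving $\hP$. We view elements of $\End(W)^{\ot2}$ as operators on $W\ot W$, and denote the flip by $P$.

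Call $\fg\subset\mathfrak{gl}(W)$ {\it Hermitian} if $\fg=\fs_0$ and $W=\fs_1$ for a simple graded Lie algebra $\fs=\fs_{-1}\oplus\fs_0\oplus\fs_1$. These representations are
\[
\C^{r_1}\ot\C^{r_2},\qquad S^2\C^r,\qquad {\bigwedge}^2\C^r,
\]
the vector representations of orthogonal algebras, a half-spin representation of $\mathfrak{so}_{10}$, and a $27$-dimensional representation of $\mathfrak e_6$. In each case $\fg=\C\oplus\fg'$ with $\fg'$ semisimple, and $\fg$ is the Lie algebra of $\Aut(\hP)$, where $\Phi\subset\P W$ is the closed orbit. Set $m=\dim\Phi+2$. Normalize the invariant form on $\fs$ so that long roots have square length $2$, and let $\Omega\in\fg\ot\fg$ be the inverse of its restriction to $\fg$. If $\Phi=\P W$, then $\Omega=1+P$.

\begin{lem}\label{casimir}
One has $P\Omega=\Omega P=\Omega$, and
\begin{equation}\label{omega}
\Omega(x\ot u)=x\ot u+u\ot x\qquad\text{for } x\in\hP,\ u\in\fg x.
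\end{equation}
Moreover, $\Omega=\kappa\,(1\ot1)+\Omega'$, where $\kappa=m/\dim W$ and $\Omega'\in\fg'\ot\fg'$ is nondegenerate.
\end{lem}

\begin{proof}
For $\xi\in W^*=\fs_{-1}$ we have $(1\ot\xi)\Omega(x\ot y)=[[y,\xi],x]$. This is symmetric in $x,y$ because $[\fs_1,\fs_1]=0$. Hence $\Omega P=\Omega$, and $P\Omega=\Omega$ since $\Omega$ commutes with $P$. The highest weight of $W$ is a long root, so $\Omega(x\ot x)=2x\ot x$ on $\hP$. Differentiating gives \eqref{omega}.

Finally, let $x\in\hP$ and $\xi(x)=1$. The operator $y\mapsto(1\ot\xi)\Omega(y\ot x)$ has trace $\kappa\dim W$. Its image lies in $\fg x$, where it acts by $u\mapsto u+\xi(u)x$. So its trace is $\dim\fg x+1=m$.
\end{proof}

The first prolongation of $\fg\subset\mathfrak{gl}(W^*)$ is the space $\fg^{(1)}$ of symmetric maps $T:W^*\times W^*\to W^*$ with $T(\xi,\cdot)\in\fg$ for all $\xi$. We use the following theorem of Cartan and Kobayashi--Nagano (see \cite{KN}, \cite[Thm.\ 1.1]{FH}). If $\fg$ is irreducible and $\fg^{(1)}\ne0$, then either $\fg$ is one of $\mathfrak{gl}$, $\mathfrak{sl}$, $\mathfrak{sp}$, $\mathfrak{csp}$, or $\fg$ is Hermitian and $\fg^{(1)}\simeq W$.

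\begin{lem}\label{prolong}
Let $\Phi\subsetneq\P W$ be the closed orbit in an irreducible representation, and let $\fg$ be the Lie algebra of $\Aut(\hP)$. Suppose that $\Psi\in\fg\ot\fg$ is nonzero and $P\Psi=\Psi$. Then $\fg$ is Hermitian, and $\Psi=\Omega\circ(1\ot N)$ for some $N\in\fg$.
\end{lem}

\begin{proof}
For $y\in W$, the transpose of $\Psi(\cdot\ot y):W\to S^2W$ belongs to $\fg^{(1)}$. The first four algebras in the theorem are transitive on $\P W$, so $\fg$ is Hermitian. The map $y\mapsto\Omega(\cdot\ot y)$ is nonzero and equivariant, hence it is an isomorphism $W\to\fg^{(1)}$. Thus $\Psi=\Omega(1\ot N)$ for some $N\in\End(W)$. Taking the trace over the first factor gives $mN\in\fg$.
\end{proof}

Together with \eqref{omega}, this implies that $\Omega$ is invariant under the whole group $\Aut(\hP)$.

By a {\it Hermitian scroll} we mean a morphism $a:\Si\to E=\C/(\Z+\Z\tau)$ together with a line bundle $L$ on $\Si$, such that the pair $(\Si,L)$ is locally trivial over $E$ with fiber $(\Phi,\OO(1))$ for a Hermitian representation. Set $\FF=a_*L$. Let $\GG$ be the bundle on $E$ of vertical vector fields on $\Si$; its fiber is $\fg'$.

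\begin{lem}\label{scroll}
A Hermitian scroll is a Jordan scroll if and only if $H^0(E,\GG)=0$. In this case $H^1(E,\GG)=0$, the bundle $\FF$ is semistable, and its sections are the functions $s:\C\to W^*$ with
\begin{equation}\label{theta}
s(z+1)=\gamma_1s(z),\qquad s(z+\tau)=e^{-2\pi i\mu z}\gamma_\tau s(z),
\end{equation}
where $\mu=\mu(\FF)$ and $\gamma_1,\gamma_\tau\in\Aut(\hP)$ are constant.
\end{lem}

\begin{proof}
For a Jordan scroll, $H^0(\GG)=0$ because stable bundles are simple. Conversely, let $H^0(\GG)=0$. Since $\GG$ is self-dual, $H^1(\GG)=0$. So the principal $\Aut(\hP)/\C^*$-bundle of $\Si$ has a holomorphic connection. Its monodromy fixes no nonzero vector of $\fg'$. The Zariski closure of the monodromy is commutative, so its Lie algebra consists of fixed vectors. Hence the monodromy is finite, and $\FF$ is semistable. Over $\C$, lift the flat trivialization of $\P\FF$ to a trivialization of $\FF$ that induces the standard one on $\det\FF$. This gives \eqref{theta}.

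If the monodromy interchanges two simple factors of $\fg'$, we pass to the corresponding double cover. Each simple factor then gives a flat bundle without sections. By \cite[Sec.\ 5]{BD}, if two commuting automorphisms of finite order of a simple Lie algebra have no common nonzero fixed vector, then the algebra is $\mathfrak{sl}_r$ and both automorphisms are inner. So each of these bundles is $\mathfrak{sl}(\EE)$ for a simple, hence stable, bundle $\EE$. The Hermitian representations whose simple factors are all of type $A$ are $\C^{r_1}\ot\C^{r_2}$, $S^2\C^r$ and $\bigwedge^2\C^r$. This gives types I--IV up to a twist by a line bundle. In types I and IV the twist can be absorbed into $\EE_1$ or $\EE$.
\end{proof}

\subsection{The brackets $\Pi_\FF$}

Let $\FF$ be of one of the types I--IV and of degree $n>0$. Set $V=H^0(\FF)^*$ and $c=m/n$. Then $\dim V=n$ and $c\mu=\kappa$.

We recall the construction of Belavin's $r$-matrix from an acyclic sheaf of Lie algebras, which goes back to Cherednik (see \cite{BG}). Since $H^*(\GG)=0$, there is a unique meromorphic section $R_0(u)$ of $\GG\ot\fg'$ whose only pole is a simple pole at $0$ with residue $\Omega'$. We view it as a function $\C\to\fg'\ot\fg'$. By uniqueness, it is invariant under the diagonal action of the monodromy, and $R_0(-u)=-PR_0(u)P$. Let $\theta$ be the odd Jacobi theta function, and set
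\[
R(u)=\kappa\,\frac{\theta'(u)}{\theta(u)}+R_0(u),\qquad R_{ij}=R(z_i-z_j),
\]
with $R_{ij}$ acting in the factors $i,j$. Then
\begin{equation}\label{cybe}
[R_{12},R_{13}]+[R_{12},R_{23}]+[R_{13},R_{23}]=0.
\end{equation}
Indeed, as a function of $z_1$ the left-hand side is a section of $\GG\ot\fg'\ot\fg'$ with at most simple poles, and its residues vanish by the invariance of $\Omega'$.

Let $\fg$ act on $W^*$ by transposition, and consider the operator
\[
D=c(\partial_z-\partial_w)-R(z-w).
\]
Since $\theta'/\theta$ decreases by $2\pi i$ under $u\mapsto u+\tau$, and $c\mu=\kappa$, the operator $D$ preserves \eqref{theta} in each variable. So it acts on meromorphic sections of $\FF\boxtimes\FF$. It is {\it skew}, i.e., it changes sign when the two factors are interchanged. We identify $S^jV^*$ with the symmetric sections of $\FF^{\boxtimes j}$ by $s_1\cdots s_j\mapsto\Sym(s_1\ot\dots\ot s_j)$, where $\Sym$ is the sum over all permutations.

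\begin{prop}\label{exist}
The formula
\begin{equation}\label{bracket}
\{s_1,s_2\}=D(s_1\ot s_2-s_2\ot s_1)
\end{equation}
defines a quadratic Poisson bracket on $V$.
\end{prop}

\begin{proof}
The right-hand side equals $\Sym D(s_1\ot s_2)$, and it has no pole because $P\Omega=\Omega$. By the Leibniz rule,
\[
\{\{s_1,s_2\},s_3\}=\Sym\,(D_{13}+D_{23})D_{12}(s_1\ot s_2\ot s_3).
\]
The cyclic sum of these expressions is
\[
-\Sym\bigl([D_{12},D_{13}]+[D_{12},D_{23}]+[D_{13},D_{23}]\bigr)(s_1\ot s_2\ot s_3).
\]
In the sum of commutators, the derivative of each $R_{ij}$ occurs twice with opposite signs. The remaining terms cancel by \eqref{cybe}.
\end{proof}

We denote by $\Pi_\FF$ the induced bracket on $\P V$.

For a quadratic bivector $\pi:V\to\bigwedge^2V$, let $B(x,y)=\pi(x+y)-\pi(x)-\pi(y)$ be its polarization. Let $\iota_z:W\to V$ be dual to evaluation at $z$, and let $\iota'_z$ be its derivative. Then \eqref{bracket} is equivalent to
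\begin{equation}\label{B}
B(\iota_zx,\iota_wy)=c\,(\iota'_zx\we\iota_wy-\iota_zx\we\iota'_wy)+(\iota_z\we\iota_w)\,\rho(z,w)(x\ot y),
\end{equation}
with $\rho(z,w)=-R(z-w)$.

\begin{lem}\label{unique}
Consider a Hermitian scroll and a skew operator $D'$ on meromorphic sections of $\FF\boxtimes\FF$. Assume that in local trivializations of the scroll
\[
D'=c'(\partial_z-\partial_w)+\rho(z,w),
\]
where $c'>0$, and $\rho$ takes values in $\fg\ot\fg$ and is holomorphic except for a simple pole on the diagonal with residue $-\Omega$. Then the scroll is a Jordan scroll, $\deg\FF=m/c'$, and $D'=D$.
\end{lem}

\begin{proof}
A change of trivialization conjugates $\rho$ and adds to it an element of $\fg\ot1+1\ot\fg$. So the $\fg'\ot\fg'$-component of $\rho$ is a global meromorphic section of $\GG\boxtimes\GG$. Pair it in the variable $z$ with a section $g$ of $\GG^*$. The residue theorem gives $(g(w)\ot1)\Omega'=0$ for all $w$, so $g=0$. Thus $H^0(\GG)=0$, and Lemma \ref{scroll} applies.

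In the trivialization \eqref{theta}, the function $h=\rho+R(z-w)$ is entire. Its component in $\fg'\ot\fg$ is a section of $\GG\ot\fg$ in $z$, so it vanishes. By symmetry, $h$ is scalar. It is $1$-periodic in $z$, and under $z\mapsto z+\tau$ it changes by the constant $2\pi i(c'\mu-\kappa)$. Hence $\partial_zh$ is constant, and so it is zero by periodicity. It follows that $c'\mu=\kappa$. By skew-symmetry, $h=0$.
\end{proof}

\subsection{The polarized bracket along a radial submanifold}

Let $\Si$ be a radial submanifold for a bracket $\Pi$ on $\P V$. By a theorem of Bondal and Polishchuk (see \cite{Bon}, \cite[Sec.\ 12]{Pol}), $\Pi$ lifts to a unique quadratic Poisson bivector $\pi$ on $V$ whose Hamiltonian vector fields $X_f=df\ip\pi$ are divergence free. Let $B$ be its polarization.

Set $m=\dim\hS$ and $c=m/n$. For $x\in\hS$, let $T_x\subset V$ be the tangent space to $\hS$, and let $U_x\subset T_x$ be the kernel of $\alpha$. Note that $x\in U_x$. We denote by $v_x$ any vector in $T_x$ with $\alpha(v_x)=1$. We will use several times the fact that a vector field on a projective manifold that lifts to an ample line bundle has a zero, by Borel's fixed point theorem.

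\begin{lem}\label{polar}
(i) One has $\{\II,\II\}\subset\II^2$, the form $\alpha$ has no zeros, and $\pi(x)\in\bigwedge^2T_x$ for $x\in\hS$.

\noindent
(ii) For $x\in\hS$, $y\in V$, $u\in T_x$ and $t$ as in \eqref{radial},
\begin{align}
\pi(x)&\equiv(c-1)\,v_x\we x&&\bmod{\textstyle\bigwedge^2U_x},\label{p1}\\
B(x,y)&\equiv c\,v_x\we y&&\bmod U_x\we V,\label{p2}\\
dt_x\ip B(x,u)&\equiv(c-1)\,u&&\bmod\im\pi(x).\label{p3}
\end{align}

\noindent
(iii) $\Si$ is not contained in a hyperplane.
\end{lem}

\begin{proof}
(i) The identity is a derivation of the Lie algebra $\II/\II^2$, so this algebra is abelian. If $\alpha$ vanished at a point $p$, we would have $t\in\C+\II+\mathfrak m_p^2$. Then $\{t,\II\}\subset\mathfrak m_p\II$, contrary to \eqref{radial}.

If $\delta$ is a local Poisson vector field and $h\in\II$, then modulo $\II$ we have
\[
\delta h\equiv\delta\{t,h\}=\{\delta t,h\}+\{t,\delta h\}\equiv0.
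\]
So $\delta$ is tangent to $\Si$. Applying this to the projections of $X_{\log\ell}$ for linear forms $\ell$, we see that $\hS$ is a Poisson submanifold.

(ii) Along $\hS$ we have $X_t=\epsilon e$, where $e$ is the Euler field. The function $\epsilon$ depends only on $\alpha$, so it is globally defined on $\Si$, hence constant. The vector field $X_t-\epsilon e$ vanishes on $\hS$, and its derivative at $x$ is
\begin{equation}\label{derivative}
y\mapsto dt_x\ip B(x,y)+t''_x(y)\ip\pi(x)-\epsilon y,
\end{equation}
where $t''_x$ is the Hessian of $t$. This operator is zero on $T_x$, and by \eqref{radial} it is the identity on $V/T_x$. Taking the trace, we get $n-m=-\epsilon n$, so $\epsilon=c-1$. This proves \eqref{p1} and \eqref{p3}, and shows that $dt_x\ip B(x,y)\equiv cy$ modulo $T_x$. The inclusion $\{\II,\II\}\subset\II^2$ says that $B(x,y)\in T_x\we V$. The last two facts give \eqref{p2}.

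(iii) Suppose $\eta\in V^*$ vanishes on $\Si$ and $\eta(y)=1$. By \eqref{p2}, the linear vector field $x\mapsto\eta\ip B(x,y)$ is tangent to $\hS$, and $\alpha$ takes the value $-c$ on it. So it has no zeros on $\Si$, which is impossible.
\end{proof}

Let $x,y\in\hS$ be such that $U_x\cap U_y=0$. By \eqref{p2},
\[
B(x,y)-c\,(v_x\we y-x\we v_y)\in(U_x\we V)\cap(U_y\we V)\simeq U_x\ot U_y.
\]
Hence there is a unique $K(x,y)\in T_x\ot T_y$ that maps to $B(x,y)$ in $\bigwedge^2V$ and satisfies
\begin{equation}\label{K}
(\alpha\ot1)K(x,y)=cy,\qquad(1\ot\alpha)K(x,y)=-cx.
\end{equation}
As a tensor field, $K$ is regular on its domain and invariant under rescaling of either factor. It is also skew: $K(y,x)=-PK(x,y)$.

\subsection{Poles of the kernel}

\begin{prop}\label{poles}
Assume that $\Si$ is in general position. Then $\alpha$ is pulled back under a smooth morphism $a:\Si\to E$ with connected fibers onto an elliptic curve. The kernel $K$ is rational, and it is regular where $a(x)\ne a(y)$.
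\end{prop}

\begin{proof}
We begin with two remarks.

First, suppose that $\alpha$ has one compact leaf. The flows of smooth vector fields dual to $\operatorname{Re}\alpha$ and $\operatorname{Im}\alpha$ permute the leaves transitively, and the leaves have trivial holonomy. So the leaves are the fibers $\Phi_z$ of a submersion $a$ onto a compact Riemann surface. The form $\alpha$ descends to a form without zeros, so this surface is an elliptic curve $E$.

Second, in this situation the addition map on the affine cones over $\Phi_z$ and $\Phi_w$ is finite for $z\ne w$, because the two fibers are disjoint. So it is generically an immersion, and $K$ is regular at a general point of $\Phi_z\times\Phi_w$. Thus a polar divisor of $K$ that does not dominate $E\times E$ lies over the diagonal. This proves the proposition in the case (G2).

Now assume (G1), and let $\sigma$ be the addition map. Then $T_x\cap T_y=0$ generically, so $K$ is rational. It has a pole: otherwise, by \eqref{K}, its contraction with a covector at a fixed point $y$ would give a vector field on $\Si$ without zeros that lifts to $\OO(1)$. Let $Z$ be an irreducible polar divisor, and let $\alpha_1,\alpha_2$ be the two pullbacks of $\alpha$. It suffices to show that $\alpha_1-\alpha_2$ vanishes on $Z$. Indeed, a slice $y=\mathrm{const}$ of $Z$ then gives a compact leaf of $\alpha$, and no polar divisor dominates $E\times E$.

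The bivector $\pi(x)+\pi(y)+K(x,y)$ on $\hS\times\hS$ is $\sigma$-related to $\pi$. Its contraction $Y$ with $d(\xi\circ\sigma)$, for general $\xi\in V^*$, is a lift of $X_\xi$ with a pole of some order $p\geq 1$ along $Z$. The leading coefficient of $Y$ is killed by $d\sigma$, and by \eqref{K} it is also killed by $\alpha_1$ and $\alpha_2$.

We claim that this coefficient is tangent to $Z$. If not, then near a general point of $Z$ there are coordinates $(f,u)$ in which $Z=\{f=0\}$ and $Y=f^{-p}\partial_f$. For a polynomial $h$ on $V$, all the functions $Y^j(h\circ\sigma)=(X_\xi^jh)\circ\sigma$ are holomorphic. This forces $h\circ\sigma$ to be a function of $(f^{p+1},u)$. So $\sigma$ is not generically injective near this point. This contradicts (G1), since the two points $(x,y)$ and $(y,x)$ of a general fiber are not both near it.

It follows that a component of a general fiber of $\sigma|_Z$ has positive dimension, and its general tangent space contains a nonzero vector killed by $\alpha_1$ and $\alpha_2$. Let $\Xi$ be a smooth projective model of this component, of dimension $d$. We choose it so that $[x]$ and $[y]$ define morphisms to $\Si$, and $x$ defines a morphism to $\P(V\oplus\C)$. The latter is birational onto its image. Let $H$ be the pullback of the hyperplane at infinity. Since $x+y$ is constant, we have $[x]=[y]$ on $H$.

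Consider $\beta=\alpha_1-\alpha_2$ on $\Xi$. If $d=1$, then $\beta=0$ by the above. If $d\ge2$, then $\beta$ restricts to zero on $H$, so
\[
\int_\Xi i\beta\we\bar\beta\we c_1(H)^{d-1}=0.
\]
As $c_1(H)$ is represented by a semipositive form that is generically positive, again $\beta=0$. Integrating along a path in $\Xi$ that starts on $H$, we see that $\int_y^x\alpha$ is a period of $\alpha$ for general $(x,y)\in Z$. The periods form a countable set, so $\alpha_1-\alpha_2$ vanishes on $Z$.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem A}

We apply Proposition \ref{poles}. After rescaling $\Pi$, we can assume that $E=\C/(\Z+\Z\tau)$ and $\alpha=a^*dz$.

\medskip
\noindent
{\it Step 1: local triviality.} Fix a fiber $\Phi$ of $a$, a point $y\in\hS$ over another fiber, and a covector $\eta$ with $\eta(y)=1/c$. By \eqref{K}, $(1\ot\eta)K(\cdot,y)$ is a scale invariant vector field on $\hS$, defined near $\hP$, that lifts $\partial_z$. So the pair $(\Si,\OO(1))$ is locally trivial over $E$.

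Set $W=H^0(\Phi,\OO(1))^*$ and $\FF=a_*\OO(1)$. The scale invariant vector fields on $\hP$ form the Lie algebra $\fg$ of $\Aut(\hP)\subset\operatorname{GL}(W)$. In a local trivialization, the embedding of $\hS$ is given by linear maps $\iota_z:W\to V$. We do not know that they are injective on $W$, but each of them embeds $\Phi$. At the point $\iota_zx$, the space $U$ is $\iota_z(\fg x)$, and we can take $v=\iota'_zx$. By \eqref{K} and the K\"unneth formula,
\begin{equation}\label{Klocal}
K=c\,(\partial_z\ot e-e\ot\partial_w)+\rho(z,w),
\end{equation}
where $\rho$ is a meromorphic function with values in $\fg\ot\fg$, regular outside the diagonal. In particular, \eqref{B} holds with this $\rho$.

\medskip
\noindent
{\it Step 2: $\Phi$ is homogeneous.} A closed orbit of $\Aut(\hP)$ in $\Phi$ defines a closed submanifold $\Si_0\subset\Si$, fibered over $E$. For $x\in\hS_0$, let $U^0_x\subset T^0_x$ be the vertical and the full tangent spaces to $\hS_0$. We can choose $v_x\in T_x^0$. By \eqref{Klocal},
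\begin{equation}\label{orbit}
B(x,y)\equiv c\,v_x\we y\ \bmod U^0_x\we V
\end{equation}
for general $y\in\hS$. By Lemma \ref{polar}(iii) and linearity, this holds for all $y\in V$. For $u\in U_x$ it gives $dt_x\ip B(x,u)\equiv cu$ modulo $U^0_x$. Comparing with \eqref{p3}, we get
\begin{equation}\label{span}
U_x\subset U^0_x+\im\pi(x).
\end{equation}

Let $\eta\in T_x^*$ vanish on $T^0_x$. Taking $y=x$ in \eqref{orbit}, we see that $\eta\ip\pi(x)\in T^0_x$. So we have a map $N^*_{\Si_0/\Si}\to T_{\Si_0}$, together with its lift to the Atiyah algebra of $\OO(1)$.

This map is injective on every fiber. Indeed, suppose $\eta\ip\pi(x)=\lambda x$. By \eqref{p1}, the covector $\eta-\lambda\alpha/(c-1)$ lies in the kernel of $\pi(x)$, so it vanishes on $\im\pi(x)$. It also vanishes on $U^0_x$, hence on $U_x$ by \eqref{span}. Thus $\eta$ vanishes on $U_x$ and on $v_x$, so $\eta=0$.

If $\Si_0\ne\Si$, we get a connection on $\OO(1)$ along a nonzero subbundle $\mathcal D\subset T_{\Si_0}$. Then $c_1(\OO(1))$ comes from $H^1((T_{\Si_0}/\mathcal D)^*)$, so its top power is zero (this is Bott's vanishing theorem). This contradicts ampleness. Hence $\Phi$ is homogeneous, and by the Borel--Weil theorem $W$ is irreducible.

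\medskip
\noindent
{\it Step 3: the residue.} Let $p\ge1$ be the least integer for which $(z-w)^p\rho$ is holomorphic near the diagonal, and let $\Psi$ be the value of this function at a general point $z=w$. Write $\iota=\iota_w$ and $\iota'=\iota'_w$.

The left-hand side of \eqref{B} is holomorphic, so $(\iota\we\iota)\Psi(x\ot y)=0$ for $x,y\in\hP$. Since $\iota$ embeds $\Phi$, it is finite on the cone over the secant variety of $\Phi$. By Terracini's lemma, it is therefore injective on $\fg x+\fg y$ for general $x,y$. As $\Psi(x\ot y)\in\fg x\ot\fg y$, we conclude that
\[
P\Psi=\Psi.
\]

Now compare the coefficients of $(z-w)^{1-p}$ in \eqref{B}, for $y=x$ and modulo $\bigwedge^2\iota(\fg x)$. Using \eqref{p1} and $B(\iota x,\iota x)=2\pi(\iota x)$, we get
\begin{equation}\label{next}
(\iota'\ot1)\Psi(x\ot x)=-2\delta_{p,1}\,\iota'x\ot x\qquad\text{in } \bigl(V/\iota(\fg x)\bigr)\ot\fg x.
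\end{equation}
Here $\iota'x\notin\iota(\fg x)$. In particular, $\Psi\ne0$ also when $p=1$. We claim that $p=1$ and $\Psi=-\Omega$.

Suppose first that $\Phi=\P W$. Then $\iota':W\to V/\iota(W)$ is injective. If $p>1$, the same comparison of coefficients, now for arbitrary $x,y$, gives $\Psi=0$. So $p=1$, and $\Psi(x\ot x)=-2x\ot x$ by \eqref{next}. The skew-symmetry of $K$ gives $P\Psi P=\Psi$, so $\Psi P=\Psi$. Hence $\Psi=-(1+P)=-\Omega$.

If $\Phi\ne\P W$, then by Lemma \ref{prolong}, $\fg$ is Hermitian and $\Psi=\Omega(1\ot N)$ with $0\ne N\in\fg$. By \eqref{omega}, equation \eqref{next} reads
\[
\iota'x\ot Nx+\iota'(Nx)\ot x=-2\delta_{p,1}\,\iota'x\ot x.
\]
Reducing the second factor modulo $x$, we get $Nx\in\C x$ for all $x\in\hP$. So $N$ is a scalar, and then $N=-\delta_{p,1}$. This proves the claim.

\medskip
\noindent
{\it Step 4: conclusion.} We have shown that $\Si$ is a Hermitian scroll. Sections of $\FF\boxtimes\FF$ are functions on $\hS\times\hS$, so $K$ acts on them. By \eqref{Klocal} and Step 3, this operator satisfies the assumptions of Lemma \ref{unique} with $c'=m/n$. Hence $\Si$ is a Jordan scroll, $\deg\FF=n$, and the operator is $D$.

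The map $V^*\to H^0(\FF)$ is injective by Lemma \ref{polar}(iii). Both spaces have dimension $n$, so it is an isomorphism. Finally, \eqref{B} determines $B$, so $\Pi=\Pi_\FF$. \qed

\subsection{Proof of Theorem B}

(a) Since $\FF$ is semistable of slope $>2$, the map $\P(\FF^*)\to\P V$ is an embedding. In particular, distinct fibers of $\Si_\FF$ span disjoint linear spaces, which gives (G2).

Formula \eqref{B} gives \eqref{p2} for general $y\in\hS$, hence for all $y\in V$. Letting $z\to w$ with $y=x$, and using $\Omega(x\ot x)=2x\ot x$, we get \eqref{p1}. So $\Si_\FF$ is a Poisson submanifold. If $t$ is a local function with $dt|_\Si=dz$, then $X_t=(c-1)e$ on $\hS$. By \eqref{p2}, the operator \eqref{derivative} with $\epsilon=c-1$ is the identity on $V/T_x$. This is \eqref{radial}.

\medskip

For (b) and (c), recall that $q_{n,k}(E)$ is a bracket $\Pi$ on $\P V$ for $V=\Ext^1(\cB,\cA)$, where $\cA=\OO$ and $\cB$ is stable of rank $k$ and degree $n$. For nonzero $x\in V$, let
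\[
0\to\cA\xrightarrow{\,i\,}\VV_x\xrightarrow{\,p\,}\cB\to0
\]
be the corresponding extension. We use the following theorem, proved in \cite{MP} for $k=1$ and by Gorodetsky and Markarian in general (see \cite[Thm.\ 2]{GM}, \cite[Thm.\ 2.3.1]{MP2}). The map $\phi\mapsto p\phi i$ is an isomorphism from the Lie algebra $\End(\VV_x)/\C$ onto the conormal Lie algebra $\ker\Pi_x\subset V^*=\Hom(\cA,\cB)$. This description remains valid after applying an autoequivalence of the derived category to the pair $(\cA,\cB)$.

\medskip

(b) We first arrange that $\cA$ and $\cB$ are stable bundles with
\begin{equation}\label{slopes}
\mu(\cA)<0,\qquad\mu(\cB)>1.
\end{equation}
Consider the open cone spanned by their classes $(1,0)$ and $(k,n)$, and the convex hull of the lattice points in it. If this hull had only one vertex, that vertex would be at lattice distance $1$ from both sides of the cone. It would then equal $(k+1,n)/n$, which is impossible for $k<n-1$. So the hull has a bounded edge. Two adjacent lattice points on this edge form a basis of $\Z^2$, and the linear function equal to $1$ on them is positive on both classes. An element of $\operatorname{SL}_2(\Z)$ takes these two points to $(1,0)$ and $(1,1)$. A suitable autoequivalence inducing it gives \eqref{slopes}.

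Let $r_1,r_2$ be the ranks of $\cA,\cB$, let $\FF=\cA^*\ot\cB$, and let $\Si=\Si_\FF$. By \eqref{slopes}, every nonzero subbundle of $\cA$ has degree $\le-1$, and every quotient bundle of $\cB$ of rank $j>0$ has degree $\ge j+1$.

A point $x\in\hS$ over $z$ defines modifications $\cA\subset\cA_x$ and $\cB_x\subset\cB$ of colength one at $z$. The sections of $\FF$ that vanish to second order at $x$, as functions on $\hS$, form the subsheaf $\cA_x^*\ot\cB_x$, of colength $m$. All slopes of $\cA_x$ are $\le0$ and all slopes of $\cB_x$ are $\ge1$. Hence
\begin{equation}\label{ext}
\Ext^1(\cA_x,\cB_x)=0.
\end{equation}
So $\Si\to\P V$ is an immersion, with conormal space $\Hom(\cA_x,\cB_x)$. It is injective on each fiber because $\mu(\FF)>1$.

For $z\ne w$, a linear relation in $V=H^1(\FF^*)$ between nonzero vectors $u\in\FF^*_z$ and $u'\in\FF^*_w$ is given by a morphism $\psi:\cB\to\cA(z+w)$ with residues $u,u'$. If $\psi$ has rank $j$, it factors through a generic isomorphism $Q\to Q'(z+w)$, where $Q$ is a quotient bundle of $\cB$ and $Q'$ is a subbundle of $\cA$. Counting the poles of its determinant, we get
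\[
j+2\le\deg Q-\deg Q'\le\rk u+\rk u'\le2j.
\]
So $u$ and $u'$ cannot both have rank $1$, and $\Si$ is embedded.

If $u$ and $u'$ lie in tangent spaces to the Segre cones, then they have rank $\le2$. In this case $j=\rk u=\rk u'=2$, $\deg Q=3$ and $Q\simeq Q'(z+w)$. Since $\cA$ and $\cB$ are simple, the families of such $Q$ and $Q'$ have dimensions at most
\[
\chi(\cB,Q)\le r_2-2\qquad\text{and}\qquad\chi(Q',\cA)\le r_1-2.
\]
The bundle $Q$ is stable, so $Q$ and $Q'$ determine $\psi$ up to a scalar. A matrix of rank $2$ lies in the tangent spaces to the Segre variety only along a conic. Thus the pairs in $\Phi_z\times\Phi_w$ whose tangent spaces meet depend on at most $r_1+r_2-2=\dim\Phi$ parameters. Such pairs exist only if $r_1,r_2\ge2$, in which case $\dim\Phi\ge2$. This proves (G2).

Finally, $x$ is a composition $\cB\to\OO_z\to\cA[1]$, so there is an exact sequence
\[
0\to\cB_x\to\VV_x\to\cA_x\to0,
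\]
which splits by \eqref{ext}. The subspace $\Hom(\cA_x,\cB_x)\subset\End(\VV_x)$ maps onto the conormal space of $\Si$, so $\Si$ is a Poisson submanifold. A projector $\phi$ onto $\cB_x$ is unique modulo this subspace, and $[\phi,h]=h$ for every $h$ in it. These projectors therefore define a holomorphic $1$-form on $\Si$ satisfying \eqref{radial}.

\medskip

(c) By (a), it is enough to show that a Jordan scroll $\Si$ of type II, III or IV cannot be radial for $q_{n,k}$. Suppose that it is. For $x\in\hS$, let $\phi\in\End(\VV_x)$ correspond to $dt_x$, and let $\VV^\lambda$ be its generalized eigenbundles.

By \eqref{radial}, $\operatorname{ad}\phi$ acts on $\End(\VV_x)/\C$ as a projector onto $T_x^\perp$. So $\Hom(\VV^\lambda,\VV^{\lambda'})=0$ unless $\lambda'-\lambda\in\{0,1\}$. After adding a scalar to $\phi$, we have $\Hom(\VV^0,\VV^1)\ne0$, and hence $\mu(\VV^0)<\mu(\VV^1)$. Any nonzero $\VV^\lambda$ has slope greater than $\mu(\VV^0)$ or less than $\mu(\VV^1)$. So it receives a nonzero map from $\VV^0$ or admits one to $\VV^1$, which forces $\lambda\in\{0,1\}$. Thus
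\[
\VV_x=\VV^0\oplus\VV^1,\qquad T_x^\perp=\Hom(\VV^0,\VV^1),\qquad\chi(\VV^0,\VV^1)=n-m.
\]
The subbundle $\VV^1$ and the quotient $\VV^0$ do not depend on $t$, and they vary holomorphically with $x$. Consider the subspaces
\[
L_x=\ker\bigl(V\to\Ext^1(\cB,\VV^0)\bigr),\qquad L'_x=\ker\bigl(V\to\Ext^1(\VV^1,\cA)\bigr).
\]
Both contain $x$. Since $\Hom(\cB,\VV_x)=\Hom(\VV_x,\cA)=0$, we have
\begin{equation}\label{linear}
\dim L_x+\dim L'_x\ge2n-\chi(\VV^0,\cB)-\chi(\cA,\VV^1)=n-\chi(\VV^0,\VV^1)=m.
\end{equation}

We claim that $\P L_x\subset\Si$. For $y\in L_x$, the map $\cA\to\VV^0$ extends uniquely to $\VV_y\to\VV^0$. Since $\Ext^1(\VV^0,\VV^1)=0$, for $y$ near $x$ this map has a section depending holomorphically on $y$. The projectors onto its kernel give covectors $\phi_y\in\ker\Pi_y$, and $\phi_x$ acts as the identity on $T_x^\perp$. Let $h_i$ be local equations of $\Si$. As $\Si$ is a Poisson submanifold,
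\[
0=\Pi_y(\phi_y,dh_i)=\sum_jA_{ij}(y)h_j(y)
\]
for a continuous matrix $A$ with $A(x)=1$. So $y\in\hS$, which proves the claim. Dually, $\P L'_x\subset\Si$. Both linear spaces lie in the fiber $\Phi$ through $x$.

In type II the fiber contains no lines and $m\ge3$, which contradicts \eqref{linear}. In types III and IV, linear subspaces of the cone over $\Phi$ have dimension $\le m/2$. So $\dim L_x=m/2$, and $L_x$ depends holomorphically on $x$.

In type IV this selects one of the two rulings over the whole of $E$, whereas the monodromy interchanges them. In type III it gives a line subbundle of the tautological bundle on $G(2,r)$ or, when $r=4$, possibly of the quotient bundle. This is impossible, because $c_2$ of these bundles is not a multiple of $c_1^2$. \qed

\subsection{Proof of Theorem C}

Let $\Pi=\Pi_\FF$ and $\Si=\Si_\FF$.

\medskip
\noindent
{\it Step 1: $\Si$ deforms with $\Pi$.} Consider a Poisson deformation of $\Pi$ over an Artinian local algebra $(A,\mathfrak n)$. Work near a point of $\Si$, with $t$ as in \eqref{radial}. Set $J=(\II,\mathfrak n)\subset\OO\ot A$, and let $\delta=\{t,\cdot\}$ for the deformed bracket.

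The derivation $\delta$ is zero modulo $J$ and satisfies $\delta(\delta-1)=0$ on $J/J^2$. So on each quotient by a power of $J$ it satisfies a polynomial equation with nonnegative integer roots. The $J$-adic completion is therefore a product $\prod_{j\ge0}O_j$ of generalized eigenspaces, with
\[
O_iO_j\subset O_{i+j},\qquad\{O_i,O_j\}\subset O_{i+j}.
\]
The modules $O_j$ are flat over $A$, being direct summands of a flat module. Hence $\II_A=\prod_{j\ge1}O_j$ is a Poisson ideal defining a flat deformation of $\Si$. We have $\II_A^2=\prod_{j\ge2}O_j$, since this holds modulo $\mathfrak n$. So $\{\II_A,\II_A\}\subset\II_A^2$.

On the structure sheaf of any flat Poisson deformation of $\Si$, the derivation $\delta$ is nilpotent. So the ideal of such a deformation contains $\II_A$, and by flatness it equals $\II_A$. In particular, the local ideals glue.

Now consider the scheme of pairs consisting of a Poisson bracket and a smooth Poisson subvariety with $\{\II,\II\}\subset\II^2$. We have shown that it is \'etale over the scheme of Poisson brackets at the point $(\Pi,\Si)$. So every Poisson bracket $\Pi'$ close to $\Pi$ has a unique such subvariety $\Si'$ close to $\Si$.

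The projection $\Si\to E$ is the Albanese map, and its fiber is rigid. Hence the Albanese map makes $\Si'$ a Hermitian scroll. By semicontinuity and Lemma \ref{scroll}, it is a Jordan scroll $\Si_{\FF'}$. The type, the ranks and the degrees are locally constant in a family of scrolls. Since $\Si'$ spans $\P V$, we have $V^*=H^0(\FF')$.

\medskip
\noindent
{\it Step 2: $\Si'$ is radial.} Let $\alpha'$ be a holomorphic $1$-form on $\Si'$ close to $\alpha$. The vector field $\alpha'\ip\Pi'$ on $\Si'$ is vertical, so it is zero. Thus $\alpha'$ acts on the normal bundle by an endomorphism $\Lambda$. It is close to the identity, hence invertible. We have to show that it is a scalar.

We now use the notation of Lemma \ref{polar} for $\Pi'$ and $\Si'$. The proof of that lemma applies to an invertible $\Lambda$ and gives, for a constant $\epsilon$,
\[
B(x,y)\in T_x\we V,\qquad dt_x\ip B(x,y)\equiv(\Lambda_x+\epsilon)y\ \bmod T_x.
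\]
Since $\mu(\FF')>4$, we have $T_x\cap T_y=0$ whenever $x,y$ lie over different points $z,w$. So $B(x,y)$ lifts uniquely to $K(x,y)\in T_x\ot T_y$, and $K$ is regular for $z\ne w$. The vector $Y(y)=(\alpha'\ot1)K(x,y)$ depends holomorphically on $[x]\in\Phi_z$, so it is independent of $x$. For fixed $z$ we thus get a scale invariant vector field $Y$ on the cone over $\Si'\setminus\Phi_z$, such that
\[
Y(y)\equiv(\Lambda_x+\epsilon)y\ \bmod T_x\qquad\text{for all }x\in\hP_z.
\]
Hence $Y$, acting on functions, preserves each subspace $T_x^\perp\subset V^*$. It therefore preserves their intersection, which is $H^0(\FF'(-2z))$.

This linear system is very ample on $\Si'$, and $Y$ is a linear vector field for the corresponding embedding. So $Y$ induces a global vector field on $\Si'$ that has a zero. Such a field is vertical, hence zero. Thus $Y$ is a constant multiple of the Euler field, and $\Lambda_x$ is a scalar for every $x$. This scalar is constant on $\Si'$, so after rescaling $\alpha'$ we get \eqref{radial}.

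\medskip
\noindent
{\it Step 3: the component.} By Theorem A, $\Pi'$ is a multiple of $\Pi_{\FF'}$. So the set in the statement is open in the classical topology. It is also constructible and irreducible, so it is Zariski open and its closure is a component.

Stable bundles of given rank and degree differ by a line bundle of degree zero. Since $n\ne0$, the resulting bundles $\FF$ on a given curve are translates of one another (in type IV we also fix the double cover). Our family is therefore parametrized by a pair $(E,dz)$ and an element of $\operatorname{PGL}_n$. By Step 1, the bracket locally determines $\Si$, and hence also $(E,dz)$. The stabilizer of $\Si$ in $\operatorname{PGL}_n$ is finite, as $H^0(\GG)=0$. So the dimension is $2+(n^2-1)$. \qed

\subsection{Proof of Theorem D}

Since $\EE$ is exceptional, the bundle $\GG=\mathfrak{sl}(\EE)$ has no cohomology. By Serre duality, neither does $\GG\ot\omega_S$. So for every anticanonical curve $C$ we have
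\[
H^*(C,\GG)=0,\qquad H^0(S,\FF)\simeq H^0(C,\FF).
\]
In particular, $\EE|_C$ is stable when $C$ is smooth.

An equation $f\in H^0(\omega_S^{-1})$ of $C$ defines a generator $dz=\operatorname{Res}(1/f)$ of $\omega_C$. For smooth $C$, let $D_f$ be the operator characterized in Lemma \ref{unique}, with derivatives and residues taken with respect to $dz$. Let $\Pi_f$ be the corresponding multiple of $\Pi_{\FF|_C}$. The operator $D_f$ is the unique solution of a system of linear conditions, so it depends algebraically on $f$. It is homogeneous of degree $1$ in $f$. To prove that $f\mapsto\Pi_f$ is linear, it remains to show that it has no pole along the discriminant.

Take a small disc $T$ transversal to the discriminant at a general point. The family of curves $\mathcal C\to T$ has smooth total space and a nodal central fiber $C_0$, and the vector field $\partial_z$ is regular on $\mathcal C$. Let $\mathcal C^\circ$ be the complement of the node. In local trivializations on the smooth threefold $\mathcal C\times_T\mathcal C^\circ$, write $D_f=c(\partial_z-\partial_w)+\rho$.

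Suppose that $\rho$ has a pole along the central fiber. Its leading coefficient is a well defined section of $(\OO\oplus\GG)\boxtimes(\OO\oplus\GG)$ on $C_0\times C_0^\circ$. It has no pole on the diagonal, because the residue $-\Omega$ is regular over $T$. Since $H^0(C_0,\OO\oplus\GG)=\C$, this coefficient has the form $1\ot g(w)$. Skew-symmetry gives $1\ot g(w)=-g(z)\ot1$, so $g=0$, a contradiction. Hence $D_f$ has no pole, and by \eqref{bracket} neither does $\Pi_f$.

A general member of the image is Poisson, so the image consists of compatible Poisson brackets.

For $S=\P^2$ and $\FF=S^2T_{\P^2}$, the bundle $\FF\ot\omega_S\simeq\mathfrak{sl}(T_{\P^2})$ has no cohomology, and $\FF$ has degree $27$ on a cubic. The map $f\mapsto\Pi_f$ is nonzero and $\operatorname{SL}_3$-equivariant. So it is injective on the $10$-dimensional irreducible representation $H^0(\OO(3))$. \qed

\end{document}
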